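\documentclass[a4paper,leqno,11pt,twoside]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}
\usepackage[top=1.2in,bottom=1.2in,left=1in,right=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
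\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rk}{rk}

\title[Generic Prym--Torelli for Galois coverings]{The generic Prym--Torelli theorem for all Galois coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a general Galois covering of a curve of genus $g\ge 7$ is determined by its polarized Prym variety. The finite group and the ramification are arbitrary, and no smaller bound on $g$ works for all groups. This extends the generic Torelli theorems known for double coverings and for \'etale cyclic coverings. The base curve is recovered by an infinitesimal argument. For non-abelian groups, we recover the monodromy by applying the classical Torelli theorem over planar subsurfaces of the base and sliding these subsurfaces along loops.
\end{abstract}

\maketitle

\section{Introduction}

The Prym--Torelli problem asks whether a covering of curves can be reconstructed from its polarized Prym variety. For \'etale double coverings of curves of genus $g$, Friedman and Smith \cite{fs} and Kanev \cite{ka} proved that this is generically possible when $g\ge 7$. For $g=6$ the Prym map has degree $27$ (\cite{ds}), and in lower genus its fibres have positive dimension. Ramified double coverings were treated by Marcucci and Pirola \cite{mp}, and a global theorem holds when there are at least six branch points (\cite{no}).

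Results in higher degree are recent. After the infinitesimal study in \cite{lo}, generic injectivity was obtained for certain \'etale cyclic coverings of curves of genus $2$ in \cite{nos}. Naranjo, Ortega, Pirola and Spelta \cite{nops} extended it to \'etale cyclic coverings of odd prime degree of hyperelliptic curves, under numerical restrictions; see \cite{bnos, sh} for global versions. Bor\'owka and Shatsila \cite{bs} have now proved generic injectivity for all \'etale cyclic coverings in genus $g\ge 7$. Beyond cyclic groups, the results known to us concern particular groups in low genus (for instance \cite{bo, bs33}) or the differential of the Prym map (\cite{mo}). The closest result for arbitrary groups is the ``generic Torelli theorem with coefficients'' of Landesman, Litt and Sawin \cite{lls}. It reconstructs a local system on a general curve from the derivative of its period map, provided that the genus is large with respect to the rank.

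Here we solve the generic problem for all Galois coverings, in the same range as for double coverings. We work over the complex numbers. Let $\cR_{g,h}[d]$ be the coarse moduli space of Galois coverings $f:Y\ra C$ of degree $d\ge 2$, where $Y$ and $C$ are smooth connected projective curves of genera $h$ and $g$. Neither the group nor the branching type is fixed, so this space usually has many components. The Prym variety $P=P(Y,C)$ is the identity component of the kernel of the norm map $JY\ra JC$, polarized by restriction. It defines the Prym map
\[
\cP_{g,h}[d]:\cR_{g,h}[d]\lra \coprod_{\delta}\cA_{h-g}^{\delta},
\]
where $\delta$ runs over the polarization types.

\begin{thm}\label{main}
Let $g\ge 7$. For all $d\ge 2$ and all $h$, the map $\cP_{g,h}[d]$ is injective on an open subset which is dense in every component of $\cR_{g,h}[d]$.
\end{thm}

In particular, each component of the space of Galois coverings is birational to its Prym locus, and different components have different Prym loci. The case $d=2$ shows that the bound on $g$ is optimal.

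The group is read off from $P$ as in \cite{nos, bnos, bs}, and the rest of the proof has three steps. In Section \ref{sec:base} we recover $C$. We pass to a simple quotient of the group and describe the infinitesimal deformations of small rank; when the quotient is non-abelian this is done by Castelnuovo theory on the covering curve. The results of \cite{fs, ka, mp, bs} are used for double coverings and for \'etale quotients of prime order. In Section \ref{sec:branch} we recover the branch locus, by means of a theorem of Hubbard and Earle--Kra on sections of the universal curve.

The main step is to recover the monodromy. The method of \cite{lls} requires the global generation of vector bundles whose ranks are the dimensions of the irreducible representations, and this is why its genus bound depends on the group. We use the integral structure instead. If $Q\subset C$ is a planar subsurface bounded by separating curves, the homology of $f^{-1}(Q)$ lies in the lattice of $P$. When $\partial Q$ is pinched, it produces Jacobian factors in the limit of $P$. The classical Torelli theorem then identifies, \emph{canonically} up to a sign, the restrictions to $Q$ of two coverings with the same Prym variety (Section \ref{sec:planar}). In Section \ref{sec:inj} we slide $Q$ along a loop, one boundary curve at a time, and deduce that this identification extends to all of $C$.

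\section{Recovering the base curve}\label{sec:base}

We begin by fixing the notation. From now on $g\ge 7$. Let $f:Y\ra C$ be a Galois covering with group $G$ of order $d$ and reduced branch divisor $B=q_1+\dots+q_r$. The subvarieties $P$ and $f^*JC$ are complementary in $JY$, and the kernel of the polarization of $P$ is $K(P)=P\cap f^*JC$. The next lemma is \cite[Proposition 2.1]{bs} for cyclic groups, and the proof is unchanged.

\begin{lem}\label{deck}
If $C$ is not hyperelliptic, then $G$ is the group of polarized automorphisms of $P$ acting trivially on $K(P)$.
\end{lem}
\begin{proof}
These automorphisms correspond bijectively to the polarized automorphisms of $JY$ that are the identity on $f^*JC$. By the Torelli theorem, such an automorphism has the form $\pm\sigma$ for an automorphism $\sigma$ of $Y$. Then $\sigma$ acts by a scalar on $f^*H^0(\omega_C)$. Since the canonical map of $C$ is an embedding, $f\circ\sigma=f$. Hence $\sigma\in G$ and the sign is $+$. The converse is clear.
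\end{proof}

By \emph{twin families} we mean two algebraic families of coverings $f_z:Y_z\ra C_z$ and $f'_z:Y'_z\ra C'_z$ in $\cR_{g,h}[d]$, over a smooth irreducible variety $Z$, together with an isomorphism $\varphi$ between their families of polarized Prym varieties. We require that both maps $Z\ra \cM_{g,r}$ and $Z\ra \cM_{g,r'}$, given by the base curves and the branch points, are dominant. Theorem \ref{main} will follow once we know that $f_z\cong f'_z$ for very general $z$. We fix such a point and drop it from the notation. By Lemma \ref{deck}, $\varphi$ identifies the two Galois groups, so we regard it as $G$-equivariant.

Set $W=H^0(\Omega^1_P)$, so that $H^0(\omega_Y)=f^*H^0(\omega_C)\oplus W$. The space of infinitesimal deformations of $f$ is
\[
T=H^1(T_Y)^G=H^1(T_C(-B))=H^0(\omega_C^2(B))^*.
\]
An element $\xi\in T$ defines the symmetric form $(s,t)\mapsto \xi(st)$ on $H^0(\omega_Y)$, for which the two summands are orthogonal. Its restriction $\theta_\xi$ to $W$ is the image of $\xi$ under the differential of the Prym map. The Schiffer variation $\xi_x$ at $x\in C\smallsetminus B$ is evaluation at $x$, and up to a scalar
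\begin{equation}\label{schiffer}
\theta_{\xi_x}(s,t)=\sum_{y\in f^{-1}(x)}s(y)t(y).
\end{equation}
Thus $\rk\theta_{\xi_x}\le d$. We say that $\xi$ is \emph{supported} on an effective divisor $E$ if it vanishes on $H^0(\omega_C^2(B-E))$. We say that $\xi$ has \emph{small support} if it is supported on a divisor $E_1+E_2$, where $E_1$ is disjoint from $B$, all points of $E_2$ lie in $B$, and
\begin{equation}\label{small}
2\deg E_1+\deg E_2\le 7.
\end{equation}

If $G$ is abelian, $W$ is the sum of the eigenspaces $W_\chi=H^0(\omega_C\otimes L_\chi)$ for the characters $\chi\ne 1$. In this case $\theta_\xi^\chi$ denotes the restriction of $\theta_\xi$ to $W_\chi\times W_{\bar\chi}$. For a Schiffer variation it has rank at most one.

\begin{lem}\label{cyclic}
Assume that $C$ is general, that $G$ has prime order, and that $f$ is not an \'etale double covering. Let $\chi\neq 1$. If $\rk\theta^\chi_\xi\le 1$, then $\xi$ has small support.
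\end{lem}
\begin{proof}
If $f$ is \'etale, \cite[Theorem 3.5]{bs} says that $\xi$ is zero or a Schiffer variation. If $f$ is ramified, we follow the method of \cite[Section 2]{mp}. Put $L=L_\chi$ and $L'=L_{\bar\chi}$. Then $L\otimes L'=\cO_C(B)$, and we may assume $1\le \deg L\le \deg L'$. The class $\xi$ gives an extension
\[
0\ra L'^{-1}\ra F\ra \omega_C\otimes L\ra 0
\]
with coboundary map $\theta^\chi_\xi$. Hence $h^0(F)=g-1+\deg L-\rk\theta^\chi_\xi\ge g-1$, and $2h^0(F)-3>g\ge h^0(\det F)$. By \cite[Lemma X.7]{be}, this inequality implies that $F$ has a line subbundle $M$ with $h^0(M)\ge 2$. Necessarily $M=\omega_C\otimes L(-E)$ with $E$ effective, and $\xi$ is supported on $E$. Let $e=\deg E$, $A=L^{-1}(E)$ and $A'=L'^{-1}(E)=F/M$. Riemann--Roch gives
\[
\rk\theta^\chi_\xi\ge e-h^0(A)-h^0(A').
\]
Since $C$ has gonality at least $5$, we have $\deg A'\le\deg A\le \min(e-1,2g-7)$. Since $C$ has Clifford index at least $3$, a line bundle $N$ of degree at most $2g-7$ with $h^0(N)\ge 2$ satisfies $2h^0(N)\le\deg N-1$; when $h^1(N)\le 1$ this follows from Riemann--Roch. If $e\ge 4$, both $h^0(A)$ and $h^0(A')$ are therefore at most $(e-2)/2$, and the rank is at least $2$. So $e\le 3$.
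\end{proof}

For a perfect group there are no characters to work with, and we argue directly on $Y$. Put $n=h-1\ge d(g-1)$.

\begin{lem}\label{castelnuovo}
Assume that $G$ is simple and non-abelian, and that $C$ has no non-trivial automorphisms. Let $L$ be a $G$-linearized line bundle on $Y$ of degree at most $2n$, and let $V\subset H^0(L)$ be a $G$-stable subspace of dimension $s+1\ge 1$ with $3s>\deg L$. Then the image $V^2$ of $\Sym^2V\ra H^0(L^2)$ has dimension at least $3s$.
\end{lem}
\begin{proof}
The image of the map $Y\ra\PP^s$ has degree at least $s$, so this map has degree at most $2$. If the degree were $2$, the associated involution would commute with $G$. It would descend to the identity of $C$, and so would be a central element of $G$, which is impossible. Hence the map is birational. By Clifford's theorem its image has degree at least $2s$. A general hyperplane section is in linearly general position, so it imposes at least $2s-1$ conditions on quadrics (\cite[Chapter III]{acgh}). Thus $\dim V^2\ge (s+1)+(2s-1)$.
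\end{proof}

\begin{prop}\label{simple}
Let $G$ and $C$ be as in Lemma \ref{castelnuovo}. If $0\ne\xi\in T$ and $\rk\theta_\xi\le d$, then $\xi$ has small support and $\theta_\xi\neq 0$.
\end{prop}
\begin{proof}
Let $\rho\le d+g$ be the rank of $\xi$ on $H^0(\omega_Y)$. Since $d\ge 60$ and $g\geq 7$, we have
\begin{equation}\label{nrho}
n\ge d(g-1)>4(d+g)+1\ge 4\rho+1.
\end{equation}
Consider the $G$-equivariant extension $0\ra\cO_Y\ra F\ra\omega_Y\ra 0$ defined by $\xi$. It has $h^0(F)=n+2-\rho$.

Suppose that $F$ is semistable. The kernel $V\subset H^0(\omega_Y)$ of $\xi$ has dimension $n-\rho+1$, and Lemma \ref{castelnuovo} applies to it by \eqref{nrho}. The sequence $0\ra F\ra\Sym^2F\ra\omega_Y^2\ra 0$ gives
\[
h^0(\Sym^2F)\ge h^0(F)+\dim V^2\ge 4(n-\rho)+2.
\]
On the other hand $\Sym^2F=\omega_Y\otimes\End_0F$, where $\End_0F$ is self-dual and semistable of rank $3$ and degree $0$. Hence $h^0(\Sym^2F)=3n+h^0(\End_0F)\le 3n+3$. This contradicts \eqref{nrho}.

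So $F$ is unstable. Its maximal destabilizing subbundle is $\omega_Y(-D)$, for a $G$-invariant effective divisor $D$ of degree $\delta<n$, and $\xi$ vanishes on $H^0(\omega_Y^2(-D))$. Let $s=h^0(D)-1$. From $h^0(F)\le h^0(D)+h^0(\omega_Y(-D))$ we get $\rho\ge\delta-2s$. Moreover $3s\le\delta+1$: if $3s>\delta$, Lemma \ref{castelnuovo} and Clifford's theorem give $3s\le h^0(2D)\le\delta+1$. Therefore $\rho\ge(\delta-2)/3$.

Suppose that $D$ has multiplicity $j$ along a fibre of $f$ with ramification index $m$. This fibre contributes $j/m$ to $\delta/d$. The pullback of a section of $\omega_C$ vanishes to order $j$ there as soon as the section vanishes to order $\lfloor j/m\rfloor$. Hence $\xi$ has rank at most $\delta/d$ on $f^*H^0(\omega_C)$, and
\begin{equation}\label{rank}
\rk\theta_\xi\ge\frac{\delta-2}{3}-\frac{\delta}{d}.
\end{equation}
It follows that $\delta<4d$. For a section of $\omega_C^2(B)$, the corresponding order is $j$ if $m=1$, and $\lfloor (j+1)/m\rfloor\le 2j/m$ if $m>1$. So $\xi$ is supported on a divisor $E_1+E_2$ as above with $2\deg E_1+\deg E_2\le 2\delta/d<8$. This divisor is non-zero because $\xi\ne0$. Thus $\delta\ge d/2\ge 30$, and \eqref{rank} gives $\theta_\xi\ne 0$.
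\end{proof}

Passing to a quotient of $G$ only yields an isogeny of Prym varieties. For \'etale double coverings we therefore need the following complement to \cite{fs, ka}.

\begin{lem}\label{double}
Consider two families of \'etale double coverings over $Z$, both dominating $\cM_g$. If the variations of rational Hodge structure of their Prym varieties are isometric, then their very general members are isomorphic.
\end{lem}
\begin{proof}
Fix a topological \'etale double covering, and consider its Prym period map from the Teichm\"uller space $\cT_g$ to the Siegel space of genus $g-1$. Let $X$ be the smallest closed analytic subset containing the image. It is a proper subset, because $3g-3<g(g-1)/2$. The covering is trivial over a subsurface $S$ of genus $g-1$ with connected boundary, and the Prym lattice is $H_1(S,\ZZ)$. The mapping classes of $S$ then show that $X$ is stable under $\Gamma=\Sp_{2g-2}(\ZZ)$.

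The stabilizer of $X$ in $\Sp_{2g-2}(\RR)$ is a proper closed subgroup, and its Lie algebra is normalized by the Zariski dense subgroup $\Gamma$. Hence the stabilizer is discrete. After choosing markings, the given isometry is an element $\gamma\in\Sp_{2g-2}(\QQ)$ which carries the image of an open subset of $\cT_g$ to the image of another one. So $\gamma X=X$, and $\Gamma$ has finite index in $\langle\Gamma,\gamma\rangle$. This group therefore preserves a lattice in $\QQ^{2g-2}$. The $\Gamma$-stable lattices are the multiples of $\ZZ^{2g-2}$, so $\gamma\in\Gamma$. The Prym varieties are thus isomorphic, and \cite{fs, ka} applies.
\end{proof}

\begin{thm}\label{base}
For twin families, $C\cong C'$.
\end{thm}
\begin{proof}
Let $N$ be a maximal proper normal subgroup of $G$. Taking $N$-invariants, we replace the coverings by $Y/N$ and $Y'/N$, and $\varphi$ by an equivariant isometry of variations of rational Hodge structure. So we may assume that $G$ is simple. By Lemma \ref{double}, we may also assume that the coverings are not \'etale of degree $2$.

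Identify $W$ and $W'$ through $\varphi$. The tangent space of $Z$ surjects onto $T'$, so there is a linear map $\lambda:T'\ra T$ with $\theta_{\lambda(\xi')}=\theta'_{\xi'}$. We have $\dim\lambda(T')>7$. Indeed, if $G$ is non-abelian, $\xi'\mapsto\theta'_{\xi'}$ is injective by Proposition \ref{simple}. If $G$ is cyclic, the rank of this map is at least $\dim W'_\chi W'_{\bar\chi}\ge 2g-3$, by Hopf's lemma.

Let $\xi'_x$ be the Schiffer variation at $x\in C'\smallsetminus B'$. By Lemma \ref{cyclic} and Proposition \ref{simple}, $\lambda(\xi'_x)$ has small support. There are finitely many possibilities for the divisor $E_2$ in \eqref{small}. We can therefore fix $E_2$ and an integer $e$, with $2e+\deg E_2\le 7$, such that for general $x$ the class $\lambda(\xi'_x)$ is supported on $E_x+E_2$ for some $E_x$ of degree $e$ disjoint from $B$. Take $e$ minimal. Divisors of degree at most $7$ impose independent conditions on $\omega_C^2(B)$. So if two divisors $E_x$ work, their common part works too. By minimality $E_x$ is unique for general $x$, and we obtain a morphism $C'\ra C^{(e)}$.

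This morphism is not constant, since the $\xi'_x$ span $T'$ and $\dim\lambda(T')>7$. As $e\le 3$, the map $C^{(e)}\ra\Pic^e(C)$ is injective. Hence there is a non-constant map $C'\ra JC$. It is birational onto its image, because $JC$ is simple and $C'$ has genus $g$. By the theorem of Bardelli and Pirola \cite{bp}, every curve of geometric genus $g$ on the Jacobian of a very general curve $C$ of genus $g\ge 4$ is birational to $C$. Thus $C'\cong C$.
\end{proof}

\section{Recovering the branch locus}\label{sec:branch}

For $d=2$, Theorem \ref{main} is contained in \cite{fs, ka, mp}. We assume $d\ge 3$ in the rest of the paper. By Theorem \ref{base}, after shrinking $Z$ we can identify the two families of base curves, and we now compare the branch points.

Let $\cT=\cT_{g,r}$ be the Teichm\"uller space of $(C,B)$, with family of coverings $f_t:Y_t\ra C_t$, and let $t_0$ correspond to $f$. We will use the theorem of Hubbard ($r=0$) and Earle--Kra \cite{ek}: for $g\ge 3$, the only holomorphic sections of the universal curve over $\cT_{g,r}$ are the $r$ marked points.

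\begin{thm}\label{branch}
For twin families, $B=B'$.
\end{thm}
\begin{proof}
We have $H_1(Y,\QQ)=H_1(P,\QQ)\oplus f^*H_1(C,\QQ)$, and likewise for $Y'$. So $\varphi$ extends to an isometry $\Phi:H_1(Y,\QQ)\ra H_1(Y',\QQ)$ with $\Phi f^*=f'^*$. For $t\in\cT$, let $A_t$ be the principally polarized abelian variety with Hodge structure $H_1(Y_t,\QQ)$ and lattice $\Phi^{-1}H_1(Y',\ZZ)$. The map $f^*$ gives a homomorphism $u_t:JC_t\ra A_t$, whose image is complementary to $P_t=P(Y_t,C_t)\subset A_t$. For $t$ near $t_0$, the pair $(A_t,u_t)$ is $(JY'_t,f_t'^*)$ for a $G$-covering $f'_t:Y'_t\ra C_t$ in the second family.

Let $\cT^\circ\subset\cT$ be the locus where $C_t$ is not hyperelliptic. We claim that $A_t$ is the Jacobian of a smooth non-hyperelliptic curve for every $t\in\cT^\circ$.

In the moduli space of triples consisting of a curve, a principally polarized abelian variety, and a homomorphism to it from the Jacobian, those coming from $G$-coverings form a constructible set. The inverse image of its closure is a closed analytic subset of $\cT$ with non-empty interior, hence it is all of $\cT$. So each $(C_t,A_t,u_t)$ is the limit of a one-parameter family of such triples. Stable reduction gives a nodal curve $Y^*$ with an action of $G$ and an invariant map $Y^*\ra C_t$, whose general fibre is a $G$-torsor. The curve $Y^*$ is of compact type, $JY^*=A_t$, and $u_t$ is the pullback.

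Let $t\in\cT^\circ$. By Lemma \ref{deck} applied to $f_t$, at most $d$ polarized automorphisms of $A_t$ are the identity on the image of $u_t$. The group $G$ provides $d$ of them, and it acts faithfully on the product of the Jacobians of the components of $Y^*$ that dominate $C_t$. So no contracted component has positive genus, since $-1$ on its Jacobian would give one more. Suppose that $k$ components dominate $C_t$. They are isomorphic Galois coverings of degree $d/k$. Their disjoint union has $(d/k)^k\,k!$ automorphisms over $C_t$, so $(d/k)^k\,k!\le d$. As $d\ge 3$, this forces $k=1$. Hence $A_t$ is the Jacobian of a smooth curve. This curve covers $C_t$, so it is not hyperelliptic, and the claim follows.

The complement of $\cT^\circ$ has codimension $g-2\geq 2$, so $\cT^\circ$ is simply connected. On the non-hyperelliptic locus of $\cT_h$, the period map is a covering of a locally closed submanifold of the Siegel space (\cite{os}). Thus $t\mapsto A_t$ lifts to a holomorphic map $\cT^\circ\ra\cT_h$, which is $t\mapsto Y'_t$ near $t_0$. By analytic continuation, its image lies in the fixed locus of $G$, which is $\cT_{g,r'}$, and it commutes with the projections to $\cT_g$. Since $\cT_{g,r'}$ is Stein, this map extends to $\cT$. Each of the $r'$ marked points now defines a holomorphic section of the universal curve over $\cT$. By \cite{ek} we get $B'\subset B$, and equality follows by symmetry.
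\end{proof}

\section{Coverings of planar subsurfaces}\label{sec:planar}

In view of Theorems \ref{base} and \ref{branch}, we can regard $f$ and $f'$ as topological $G$-coverings of one oriented surface $\Sigma$, with the same branch set $B$. Let $\Lambda\subset H_1(Y,\ZZ)$ and $\Lambda'\subset H_1(Y',\ZZ)$ be the kernels of $f_*$ and $f'_*$. Then $\varphi:\Lambda\ra\Lambda'$ is a $G$-equivariant isometry for the intersection forms. It respects the Hodge structures on an open subset of $\cT$, and therefore at every point of $\cT$. In this section we derive from $\varphi$ isomorphisms between the coverings over certain subsurfaces.

A \emph{planar piece} is a compact connected subsurface $Q\subset\Sigma\smallsetminus B$ of genus $0$ with the following two properties:
\begin{itemize}
\item the components $S_1,\dots,S_k$ of its complement have positive genus and connected boundary;
\item at least five boundary curves of $Q$ have non-trivial monodromy for $f$.
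\end{itemize}
Collapsing the boundary curves to points, we obtain a pointed sphere $\overline Q$ and possibly disconnected $G$-coverings $Y_Q$ and $Y'_Q$ of $\overline Q$. By Riemann--Hurwitz, the components of $Y_Q$ have genus at least $2$. Every loop in $Q$ is null-homologous in $\Sigma$, so $H_1(f^{-1}(Q),\ZZ)$ maps to $\Lambda$.

A \emph{matching of sign} $\varepsilon=\pm1$ over $Q$ is an isomorphism $\psi:f^{-1}(Q)\ra f'^{-1}(Q)$ of $G$-coverings of $Q$ such that
\[
\langle\varphi x,\psi_*y\rangle=\varepsilon\langle x,y\rangle\qquad\text{for all }x,y\in H_1(f^{-1}(Q),\ZZ).
\]
A matching restricts to a matching of the same sign over any smaller planar piece. An isotopy of $\Sigma$ fixing $B$ lifts to isotopies of $Y$ and $Y'$, so it carries matchings to matchings of the same sign. We call $Q$ \emph{hyperelliptic} if the components of $Y_Q$ are hyperelliptic for a general complex structure on the pointed sphere $\overline Q$.

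\begin{prop}\label{matching}
Let $Q$ be a planar piece.
\begin{enumerate}
\item There is at most one matching of each sign over $Q$.
\item If $Q$ is not hyperelliptic, exactly one sign occurs.
\item If $Q$ is hyperelliptic, both signs occur, and at most three boundary curves of $Q$ have monodromy of order greater than $2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\tau$ be a power of the product of the Dehn twists about the components of $\partial Q$, chosen so that it lifts to products of Dehn twists on $Y$ and on $Y'$. The conjugates of $\varphi$ by the powers of $\tau$ are again isomorphisms of polarized Hodge structures at every point of $\cT$. There are only finitely many such isomorphisms, so after replacing $\tau$ by a power we can assume that it commutes with $\varphi$.

Choose complex structures on the pointed surfaces $\overline Q$ and $\overline S_i$, and a one-parameter degeneration of $(C,B)$ to the resulting nodal curve. After a base change, $\varphi$ is an isomorphism of variations over the punctured disc, so it respects the limit mixed Hodge structures. In $H_1(Y,\ZZ)$, the step $W_{-2}$ of the weight filtration is spanned by the components of $f^{-1}(\partial Q)$, and $W_{-1}=W_{-2}^\perp$. The quotient $W_{-1}/W_{-2}$ is the homology of the normalization of the limit of $Y$. Moreover $W_{-2}\subset\Lambda$ and $H_1(\Sigma,\ZZ)=\bigoplus H_1(\overline S_i,\ZZ)$. Hence $(\Lambda\cap W_{-1})/W_{-2}$ is the lattice of the polarized product $JY_Q\times\prod P_i$, where $P_i$ is the Prym variety of the possibly disconnected covering of $\overline S_i$. We obtain an equivariant polarized isomorphism
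\begin{equation}\label{limit}
JY_Q\times\prod_iP_i\;\cong\; JY'_Q\times\prod_iP'_i,
\end{equation}
whose effect on lattices does not depend on the complex structures.

A polarized abelian variety is a product of indecomposable polarized abelian subvarieties, and these subvarieties are unique (\cite{de}). Let $Y_v$ be a component of $Y_Q$. Then \eqref{limit} sends $JY_v$ onto an indecomposable factor of $JY'_Q$ or of some $P'_i$. In the second case $JY_v$, and hence $Y_v$, would stay constant when the marked points of $\overline Q$ move. This is impossible, because $Y_v$ has finitely many automorphisms and the Galois covering $Y_v\ra\overline Q$ has at least five branch points. So $JY_v$ is sent onto the Jacobian of a component $Y'_v$ of $Y'_Q$.

By the Torelli theorem, this map is $\varepsilon\psi_*$ for a sign $\varepsilon$ and an isomorphism $\psi:Y_v\ra Y'_v$. If $Y_v$ is hyperelliptic, either sign can be used. Automorphisms of a curve of genus at least $2$ act faithfully on its homology. Hence $\psi$ commutes with the stabilizer of $Y_v$, and it extends to a $G$-equivariant isomorphism $Y_Q\ra Y'_Q$. The induced automorphism of $\overline Q\cong\PP^1$ sends at least five marked points to marked points. If the marked points are general, it is the identity. Thus $\psi$ is an isomorphism of coverings of $Q$. It satisfies $\varphi x\equiv\varepsilon\psi_*x$ modulo $W'_{-2}$, so it is a matching.

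Let $\psi_1$ be any matching, of sign $\varepsilon_1$. Then $\psi^{-1}\psi_1$ is an automorphism of $Y_Q$ over $\overline Q$ acting as $\varepsilon\varepsilon_1$ on homology. It is the identity if $\varepsilon_1=\varepsilon$, and the hyperelliptic involution $\iota$ on each component otherwise. In the latter case $Y_v/\iota\ra\overline Q$ is a Galois covering of genus $0$, so it has at most three branch points. This proves all three assertions.
\end{proof}

It remains to compare the signs of different pieces. For this we use the extension data of the limit, as in \cite{bp} and in the Torelli theorem for stable curves (see \cite{cv}).

\begin{lem}\label{vanishing}
Let $Q$ be a non-hyperelliptic planar piece, and let $\psi$ be its matching, of sign $\varepsilon$. Then $\varphi[a]=\varepsilon[\psi(a)]$ in $\Lambda'$ for every oriented component $a$ of $f^{-1}(\partial Q)$.
\end{lem}
\begin{proof}
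We keep the degeneration of the previous proof, with general marked points. Let $\Gamma$ be the dual graph of the limit of $Y$. Its edges are the curves $a$, and each of them has exactly one end at a component of $Y_Q$. The lattice $H_1(\Gamma,\ZZ)$ is dual to $W_{-2}$, so $\varphi$ induces an isomorphism $\varphi_0:H_1(\Gamma,\ZZ)\ra H_1(\Gamma',\ZZ)$. Since $\varphi$ commutes with $\tau$, the map $\varphi_0$ preserves the monodromy pairing $(z,z')=\sum_a z_az'_a/m_a$, where $m_a$ is the degree of $f$ on $a$. A non-zero cycle is a simple circuit if and only if it is not a sum of two non-zero cycles $z,z'$ with $(z,z')\ge 0$. Hence $\varphi_0$ sends simple circuits to simple circuits.

For a cycle $z$ and a component $Y_v$ of $Y_Q$, let $z_v$ be the divisor on $Y_v$ with coefficient $z_a$ at the node $a$. The homomorphism $z\mapsto(\cO(z_v))_v\in JY_Q$ is the extension class of the semi-abelian variety whose lattice is the image of $H_1(f^{-1}(Q),\ZZ)$ in $\Lambda$. This semi-abelian variety is carried by $\varphi$ to its counterpart for $f'$. Therefore
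\[
(\varphi_0z)_{\psi(v)}\sim\varepsilon\,\psi(z_v).
\]
If $z$ is a simple circuit, each side is zero or the difference of two distinct points. As $Y_v$ is not hyperelliptic, the two divisors are equal. Simple circuits generate $H_1(\Gamma,\ZZ)$, so $(\varphi_0z)_{\psi(a)}=\varepsilon z_a$ for all $z$ and $a$. This is the dual of the statement.
\end{proof}

A \emph{handle} is a subsurface of $\Sigma\smallsetminus B$ of genus one with connected boundary. We call it \emph{abelian} if the monodromy of $f$ along its boundary is trivial, and \emph{involutive} if this monodromy has order $2$.

\begin{lem}\label{sign}
Let $H$ and $H_1$ be disjoint involutive handles. Then all non-hyperelliptic planar pieces having $H$ as a complementary component have the same sign.
\end{lem}
\begin{proof}
The curve $\partial H$ has $d/2$ lifts to $Y$, which we orient compatibly with $\partial H$. If two such pieces had opposite signs, Lemma \ref{vanishing} would give a permutation $\mu$ of these lifts with $[\mu(a)]=-[a]$. Their classes would then span a group of rank at most $d/4$.

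On the other hand, this rank is the first Betti number of the dual graph of $f^{-1}(\partial H)$ in $Y$. It equals $d/2-d/|G_1|-d/|G_2|+1$, where $G_1$ and $G_2$ are the monodromy groups of the two sides of $\partial H$. Each $G_i$ contains a commutator of order $2$, so $|G_i|\ge 8$. Hence the rank is greater than $d/4$, a contradiction.
\end{proof}

\section{Generic injectivity of the Prym map}\label{sec:inj}

We keep the setting of Section \ref{sec:planar} and prove that $f$ and $f'$ are isomorphic. If $G$ is abelian there are no planar pieces, but in that case the infinitesimal data suffice, as in \cite[Section 4]{bs}.

\begin{prop}\label{abelian}
If $G$ is abelian, then $f\cong f'$.
\end{prop}
\begin{proof}
Let $\chi$ be a character of order $m>1$. Then $L_\chi^m\cong\cO_C(\sum n_iq_i)$ with $0\le n_i<m$, and $L_\chi$ and the $n_i$ determine the cyclic covering $Y/\ker\chi$.

The bundle $\omega_C\otimes L_\chi$ has no base points. Otherwise $L_\chi\cong\cO_C(x-y)$ with $x\ne y$, or $L_\chi\cong\cO_C(x)$. In the first case $C$ has a map to $\PP^1$ with two points of total ramification, and such curves depend on at most $2g-1$ moduli. In the second case $\sum n_iq_i\sim mx$ with at least two $n_i$ non-zero, which fails for general $q_i$.

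By \eqref{schiffer}, the kernel of $\theta^\chi_{\xi_x}$ in $W_\chi$ is thus the hyperplane of sections vanishing at $x$. The same holds for $f'$, with the same tangent vector $\xi_x$ to $\cT$. So $\varphi$ identifies the morphisms defined by $|\omega_C\otimes L_\chi|$ and $|\omega_C\otimes L'_\chi|$, and $L_\chi\cong L'_\chi$. Since the $q_i$ are very general, also $n_i=n'_i$. Therefore $Y/\ker\chi\cong Y'/\ker\chi$ over $C$ for all $\chi$. The function fields of these quotients generate those of $Y$ and $Y'$, and the result follows.
\end{proof}

Assume now that $G$ is not abelian, and fix $p\in\Sigma\smallsetminus B$. We consider standard bases $a_1,b_1,\dots,a_g,b_g,x_1,\dots,x_r$ of $\pi=\pi_1(\Sigma\smallsetminus B,p)$, with the relation $c_1\cdots c_g\,x_1\cdots x_r=1$, where $c_i=a_ib_ia_i^{-1}b_i^{-1}$. Such a basis determines disjoint handles $H_1,\dots,H_g$, joined to $p$ by arcs $\lambda_1,\dots,\lambda_g$ that meet only at $p$. The following substitutions preserve the relation and the conjugacy classes of the $x_j$, so they produce new standard bases:
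\begin{align}
(a_i,b_i,a_{i+1},b_{i+1})&\mapsto(c_ia_{i+1}c_i^{-1},\,c_ib_{i+1}c_i^{-1},\,a_i,\,b_i),\label{m1}\\
(a_i,b_i,a_{i+1},b_{i+1})&\mapsto(a_iu,\,u^{-1}b_iu,\,u^{-1}a_{i+1}u,\,b_{i+1}u),& u&=b_i^{-1}a_{i+1},\label{m2}\\
(a_g,b_g,x_1)&\mapsto(a_gu,\,u^{-1}b_gu,\,u^{-1}x_1u),& u&=b_g^{-1}x_1.\label{m3}
\end{align}
So does $(a_i,b_i)\mapsto(a_i,b_ia_i)$. A handle whose generators are kept by a substitution is unchanged, and so is its arc.

\begin{lem}\label{handles}
There is a standard basis with at most one abelian handle.
\end{lem}
\begin{proof}
In this proof we identify loops with their monodromy in $G$. Call a basis \emph{maximal} if it has the largest possible number of non-abelian handles. By \eqref{m1} and its inverse, an abelian handle can be moved to any position without changing any of the elements of $G$ involved. The second commutator produced by \eqref{m2} is conjugate to $[a_{i+1},b_i^{-1}a_{i+1}b_{i+1}]$. Therefore:

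\smallskip
$(*)$ if $H_{i+1}$ is abelian and $a_{i+1}$ does not commute with $b_i$, then \eqref{m2} makes $H_{i+1}$ non-abelian.

\smallskip
\textbf{Claim 1:} In a maximal basis, the generators of any two abelian handles commute.

Otherwise we can arrange that the handles are $H_1,H_2$ and that $b_1$ does not commute with $a_2$. Apply \eqref{m2}. By $(*)$ the new $c_2$ is non-trivial, and so is the new $c_1$, because $c_1c_2=1$ still holds. This contradicts maximality.

\smallskip
\textbf{Claim 2:} A maximal basis has a non-abelian handle.

Otherwise every basis is maximal, so in every basis the $a_i,b_i$ generate an abelian group. By \eqref{m3}, $x_1$ commutes with $a_i,b_i$ for $i<g$, and hence for all $i$ by reordering the handles. Braid moves bring any $x_j$ unchanged to the first position. So in every basis the $a_i,b_i$ are central. Using \eqref{m3} again, the $x_j$ are central too, and $G$ is abelian, a contradiction.

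\smallskip
Suppose now that a maximal basis has two abelian handles. We can place them just after a non-abelian one; call these three handles $H_1,H_2,H_3$, with $c_1\ne1$. The group $A=\langle a_2,b_2,a_3,b_3\rangle$ is abelian by Claim 1. We may assume that $A$ does not centralize $\langle a_1,b_1\rangle$. Indeed, if it does, \eqref{m2} applied to $H_1,H_2$ leaves $c_1$ and $c_2$ unchanged, and the new generators $a_1b_1^{-1}a_2$ and $b_2b_1^{-1}a_2$ do not commute.

Replacing $b_1$ by $b_1a_1$ if needed, we may assume that $A$ does not centralize $b_1$. Changes of basis in $H_2\cup H_3$ act on the generators of $A$ through the whole group $\Sp_4(\ZZ)$. So we can arrange that neither $a_2$ nor $a_3$ commutes with $b_1$. Now apply \eqref{m2} to $H_1,H_2$. The new $H_2$ is non-abelian by $(*)$, so the new $H_1$ is abelian by maximality. By Claim 1, its generator $u^{-1}b_1u=a_2^{-1}b_1a_2$ commutes with $a_3$. Then $b_1$ commutes with $a_3$, a contradiction.
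\end{proof}

Since $g\ge 7$, we can fix a standard basis in which $H_1,\dots,H_6$ are non-abelian. Suppose given five or six disjoint non-abelian handles, joined to $p$ by arcs meeting only at $p$. A regular neighbourhood of the union of the arcs and the boundaries of the handles is a planar piece. Let $Q_0$ be the piece obtained from $H_1,\dots,H_6$ and $\lambda_1,\dots,\lambda_6$.

We call such a piece \emph{admissible} if it has six handles, at least five of which are among $H_1,\dots,H_6$; the arcs are arbitrary. Two admissible pieces are \emph{adjacent} if they share five handles together with their arcs. Let $\cC$ be the set of admissible pieces that can be joined to $Q_0$ by a chain of adjacent ones.

\begin{lem}\label{common}
There are a sign $\varepsilon$ and a bijection $\psi_p:f^{-1}(p)\ra f'^{-1}(p)$ such that every $Q\in\cC$ has a matching of sign $\varepsilon$ which equals $\psi_p$ over $p$.
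\end{lem}
\begin{proof}
We first find $\varepsilon$. Suppose that $Q_0$ is hyperelliptic. By Proposition \ref{matching}(3), at least three of $H_1,\dots,H_6$ are involutive, and any two admissible pieces share one of them. By Lemma \ref{sign}, all non-hyperelliptic admissible pieces have the same sign. The hyperelliptic ones admit both signs, so a common sign exists.

Suppose that $Q_0$ is not hyperelliptic, and let $\varepsilon$ be its sign. Let $Q$ be adjacent to a piece admitting the sign $\varepsilon$, and assume that $Q$ does not admit it. Then $Q$ is non-hyperelliptic of sign $-\varepsilon$. The piece formed by the five common handles admits both signs, so it is hyperelliptic and two of its handles are involutive. One of these two is also a handle of $Q_0$, which contradicts Lemma \ref{sign}. By induction, all pieces in $\cC$ admit the sign $\varepsilon$.

Finally, the matchings of sign $\varepsilon$ of two adjacent pieces agree over the piece formed by their five common handles, by Proposition \ref{matching}(1). In particular they agree over $p$.
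\end{proof}

Let $\pi'\subset\pi$ be the subgroup of loops whose monodromies on $f^{-1}(p)$ and on $f'^{-1}(p)$ are intertwined by $\psi_p$. The next lemma is the step that passes from planar pieces to the whole surface.

\begin{lem}\label{sliding}
Suppose that six handles of some standard basis, with their arcs, form a piece $Q\in\cC$. Then every element $w$ of that basis which is not a generator of one of these six handles lies in $\pi'$.
\end{lem}
\begin{proof}
The simple loop $w$ avoids the six handles and meets their arcs only at $p$. Both of its ends lie in the same sector between two consecutive arcs. Number the arcs $\mu_1,\dots,\mu_6$ cyclically, starting from the one next to the incoming end of $w$. Let $w\mu_j$ be the arc that leaves $p$ parallel to $w$ and, just before returning to $p$, turns to follow $\mu_j$. Using nested parallel copies of $w$, for each $0\le j\le 6$ the arcs
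\[
w\mu_1,\dots,w\mu_j,\ \mu_{j+1},\dots,\mu_6
\]
are simple and meet only at $p$. They define admissible pieces $Q^j$, with $Q^0=Q$ and $Q^j$ adjacent to $Q^{j+1}$. So all of them belong to $\cC$, and their matchings of sign $\varepsilon$ equal $\psi_p$ over $p$.

In $Q^6$ all six arcs start by running along $w$. Hence an isotopy in which $p$ travels once along $w$ carries $Q^6$ to $Q^0$. It carries the matching of $Q^6$ to that of $Q^0$, and it acts on the fibres over $p$ by the monodromies of $w$. Therefore $\psi_p$ intertwines these monodromies.
\end{proof}

\begin{thm}\label{nonabelian}
If $G$ is not abelian, then $f\cong f'$.
\end{thm}
\begin{proof}
It is enough to show that $\pi'=\pi$. By Lemma \ref{sliding} applied to $Q_0$, the subgroup $\pi'$ contains all the $x_j$, and the $a_i,b_i$ with $i\ge 7$.

Fix $i\le 6$. Using \eqref{m1}, move the seventh handle to the position just after $H_i$. This does not change $H_1,\dots,H_6$ or their arcs. So the generators $a,b$ of the moved handle lie in $\pi'$, by Lemma \ref{sliding}. If the moved handle is non-abelian, we can use it in place of $H_i$ to form a piece adjacent to $Q_0$. Then $a_i,b_i\in\pi'$ by the same lemma.

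If the moved handle is abelian, apply \eqref{m2} to $(a_i,b_i,a,b)$, with $u=b_i^{-1}a$. The product of the two new commutators has the same monodromy as $c_i$, so one of the two new handles is non-abelian. In place of $H_i$, it gives a piece adjacent to $Q_0$. Thus the generators of the other new handle lie in $\pi'$. In particular, $\pi'$ contains $u^{-1}b_iu=a^{-1}b_ia$ or $bu=bb_i^{-1}a$. In both cases $b_i\in\pi'$. The same argument, starting from the generators $(a_i,b_ia_i)$ of $H_i$, gives $b_ia_i\in\pi'$. Hence $a_i\in\pi'$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
As noted in Section \ref{sec:branch}, we may assume $d\ge 3$. Write $\cR=\cR_{g,h}[d]$, and let $Z$ be an irreducible component of the fibre product of $\cR$ with itself over the target of the Prym map. If each projection of $Z$ dominates a component of $\cR$, then a generically finite base change of $Z$ carries twin families. By Proposition \ref{abelian} and Theorem \ref{nonabelian}, their very general members are isomorphic, so $Z$ lies in the diagonal. For each of the finitely many other components, one of the two projections has nowhere dense image. We remove the closures of these images from $\cR$. The Prym map is injective on the remaining dense open set.
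\end{proof}

\begin{rem}
The argument does not treat non-Galois coverings. The group action is essential in Proposition \ref{matching}, where it ensures that five branch points force \emph{every} component of $Y_Q$ to have genus at least $2$. For an arbitrary covering some components may be rational, and the Torelli theorem then matches only part of the sheets.
\end{rem}

\end{document}
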